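\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathcal P}
\newcommand{\Fl}{\mathcal Fl}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\UToep}{\operatorname{UToep}}
\newcommand{\nn}{\mathfrak n}
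\newcommand{\bk}{\mathbf k}
\newcommand{\bt}{\mathbf t}
\newcommand{\ep}{\varepsilon}
\newcommand{\inv}{^{-1}}

\title[Toeplitz matrices and the monotone conjecture]{Totally positive Toeplitz matrices and the monotone conjecture in real Schubert calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Mukhin, Tarasov and Varchenko, a Schubert problem in a Grassmannian has only real solutions if its flags osculate a rational normal curve at real points. For flag varieties this is false, but the monotone conjecture of Ruffo, Sivan, Soprunova and Sottile predicts that it becomes true once the conditions are placed along the curve in the right order. We prove this conjecture. Our tool is the description, due to Rietsch, of a totally positive Toeplitz matrix as the positive critical point of a superpotential. It yields an inequality for products of unipotent matrices, which forces the Schubert varieties to be transverse at real points. The same inequality applies to any chain of flags that differ by totally positive Toeplitz matrices. It also proves the monotone secant conjecture for flags whose points are taken in order, and for arbitrary secant flags if the partitions are rectangles. Its infinitesimal version proves the Shapiro conjecture for the Cayley plane and the Freudenthal variety.
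\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\PP$ be the space of complex polynomials in $x$ of degree at most $n$, with basis $1,x,x^2/2!,\dotsc,x^n/n!$, and let $E=d/dx$. The translation $f(x)\mapsto f(x+t)$ is given by the Toeplitz matrix
\begin{equation}\label{e:exp}
\exp(tE)=\begin{pmatrix}
1&t&t^2/2!&\cdots&t^n/n!\\
&1&t&\ddots&\vdots\\
&&\ddots&\ddots&t^2/2!\\
&&&1&t\\
&&&&1
\end{pmatrix},
\end{equation}
which is totally positive for $t>0$. Let $F(t)$ be the flag whose subspace $F^p(t)$ of codimension $p$ consists of the multiples of $(x+t)^p$. Then $F(t)=\exp(tE)F(0)$, and these are the osculating flags of the rational normal curve $t\mapsto (x+t)^n$.

Fix a nonempty set $K\subseteq\{1,\dotsc,n\}$. Let $X=\Fl(K)$ be the variety of partial flags $V_\bullet=(V_k)_{k\in K}$ in $\PP$, where $\dim V_k=k$, and set $D=\dim X$. A complete flag $F$, an element $k\in K$ and a partition $\lambda$ in the $k\times(n+1-k)$ rectangle determine a Schubert variety $X_{k,\lambda}(F)\subseteq X$ of codimension $|\lambda|$, defined by a condition on $V_k$ alone. By a \textit{Schubert problem} we mean a sequence $(k_i,\lambda_i)_{i=1}^s$. Its \textit{weight} is $\sum|\lambda_i|$, and its \textit{solutions} for the flags $F_1,\dotsc,F_s$ are the complex points of
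\begin{equation}\label{e:intersection}
X_{k_1,\lambda_1}(F_1)\cap\dotsb\cap X_{k_s,\lambda_s}(F_s).
\end{equation}
We say that \eqref{e:intersection} is \textit{real and transverse} if it is a finite set of real points, at each of which the Schubert varieties are smooth and meet transversally. The following theorem was conjectured by B.~and M.~Shapiro.

\begin{theorem}[\cite{MTV1,MTV2}]\label{t:MTV}
Suppose $X$ is a Grassmannian. For a Schubert problem of weight $D$ and flags $F_i=F(t_i)$ with distinct real $t_i$, the intersection \eqref{e:intersection} is real and transverse.
\end{theorem}

The case of $2$-planes was proved first, by Eremenko and Gabrielov \cite{EG}. Mukhin, Tarasov and Varchenko obtained the general case from the Bethe ansatz for the Gaudin model, and a topological proof was later found by Levinson and Purbhoo \cite{LP}.

The Shapiro conjecture was originally made for all flag varieties, but in that generality Sottile found a counterexample \cite{So1}. After extensive computations, Ruffo, Sivan, Soprunova and Sottile \cite{RSSS} proposed a corrected version. Call a Schubert problem \textit{monotone} if $k_1,\dotsc,k_s$ is weakly increasing or weakly decreasing. Their \textit{monotone conjecture} says that Theorem~\ref{t:MTV} holds for monotone problems on any $\Fl(K)$, provided $t_1<\dotsb<t_s$. (They allow cyclically ordered points of $\R\mathbb P^1$, which is equivalent by a M\"obius transformation.) Eremenko, Gabrielov, Shapiro and Vainshtein \cite{EGSV} proved it for $K=\{n-1,n\}$. To our knowledge this family, its dual and the Grassmannians are the only families of flag varieties for which it has been established.

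The aim of this paper is to prove the monotone conjecture using the total positivity of the matrix \eqref{e:exp}. Let us describe the results.

\subsection{} Our main result is the following theorem, which is proved in Section~\ref{s:monotone}.

\begin{mainthm}\label{t:monotone}
For every $K$, every monotone Schubert problem of weight $D$ and all real $t_1<\dotsb<t_s$, the intersection \eqref{e:intersection} with $F_i=F(t_i)$ is real and transverse.
\end{mainthm}

We do not use Theorem~\ref{t:MTV}, so we also obtain a short new proof of it.

\subsection{} The idea behind the proof is taken from Rietsch's work on Toeplitz matrices. In \cite{R25} she parametrises the finite totally positive Toeplitz matrices over Puiseux series, and then tropically, by viewing each of them as the unique positive critical point of a Laurent polynomial with positive coefficients, the superpotential of the flag variety. Over $\R$ this point of view goes back to her paper \cite{R06}. We use it for another purpose. The critical point is a strict minimum, and the resulting inequalities can be added up along a chain of Toeplitz matrices.

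Let $U_-$ be the group of real lower-triangular unipotent matrices. A \textit{Toeplitz chain} is a sequence $u_1,\dotsc,u_s$ of real upper-triangular unipotent Toeplitz matrices such that every $u_i\inv u_{i+1}$ is totally positive. An example is $u_i=\exp(t_iE)$ with $t_1<\dotsb<t_s$.

\begin{mainthm}\label{t:inequality}
Let $u_1,\dotsc,u_s$ be a Toeplitz chain. If the elements $g_i\in u_iU_-u_i\inv$ are sufficiently close to $1$ and satisfy $g_1g_2\dotsm g_s=1$, then
\[
\sum_{i=1}^s\tr(Eg_i)\ \ge\ 0,
\]
with equality only if $g_1=\dotsb=g_s=1$.
\end{mainthm}

The link with Schubert calculus is as follows. A failure of transversality at a real point is a nontrivial relation $\sum N_i=0$ among conormal vectors, which are nilpotent matrices. Monotonicity turns this into the relation $\prod(1+\ep N_i)=1$, and this gives a forbidden case of equality in Theorem~\ref{t:inequality}. To pass from transversality to reality we follow Sottile's strategy \cite{So1,So2} of deforming from a degenerate configuration.

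\subsection{} Theorem~\ref{t:inequality} is not restricted to the curve \eqref{e:exp}. Each gap $t_{i+1}-t_i$ may be replaced by a totally positive Toeplitz matrix, which depends on $n$ parameters.

\begin{mainthm}\label{t:Toeplitz}
For every monotone Schubert problem of weight $D$ and every Toeplitz chain, the intersection \eqref{e:intersection} with $F_i=u_iF(0)$ is real and transverse.
\end{mainthm}

We turn to secant flags. For $\bt=(t_1,\dotsc,t_n)\in\R^n$ let $F^p(\bt)$ be the space of multiples of $(x+t_1)\dotsm(x+t_p)$ in $\PP$. Its annihilator is the secant space at $t_1,\dotsc,t_p$ of the rational normal curve of evaluation functionals $f\mapsto f(-t)$. Call $\bt^{(1)},\dotsc,\bt^{(s)}$ \textit{separated} if $\max\bt^{(i)}<\min\bt^{(i+1)}$ for all $i$. After passing to annihilators, the \textit{monotone secant conjecture} \cite{HHMST} is Theorem~\ref{t:monotone} for the flags $F(\bt^{(i)})$ of separated tuples. Its Grassmannian case is the \textit{secant conjecture} \cite{GHH}. Karp and Purbhoo \cite{KP} proved the reality assertion of the secant conjecture for Schubert divisors, building on a link with total positivity found by Karp \cite{Ka}.

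We call $\bt$ \textit{ordered} if each $t_p$ is either the smallest or the largest of $t_p,\dotsc,t_n$. Increasing and decreasing tuples are ordered.

\begin{mainthm}\label{t:secant}
Consider a monotone Schubert problem of weight $D$ and separated tuples $\bt^{(1)},\dotsc,\bt^{(s)}$. Suppose that for each $i$ either $\bt^{(i)}$ is ordered or $\lambda_i$ is a rectangle. Then the intersection \eqref{e:intersection} with $F_i=F(\bt^{(i)})$ is real and transverse.
\end{mainthm}

This falls short of the full monotone secant conjecture. We do not treat a non-rectangular partition attached to a tuple that is not ordered.

\subsection{} Part of the argument makes sense in every Lie type. Let $G$ be a simple group with a split real structure and opposite real Borel subgroups $B_\pm$, and let $e$ be a sum of nonzero real root vectors, one for each simple root. Schubert cells in $G/P$ are taken to be $B_-$-orbits.

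\begin{mainthm}\label{t:types}
Suppose the parabolic subgroup $P$ has abelian unipotent radical. Let $C_1,\dotsc,C_s$ be Schubert cells in $G/P$ and let $t_1,\dotsc,t_s$ be distinct real numbers. Then the translates $\exp(t_ie)C_i$ are transverse at every common real point. If moreover $G$ is simply laced and the codimensions add up to $\dim G/P$, then the intersection of their closures is real and transverse.
\end{mainthm}

For maximal orthogonal Grassmannians, reality and transversality were deduced from Theorem~\ref{t:MTV} by Purbhoo \cite{Pu}. We know of no earlier proof for the Cayley plane or the Freudenthal variety. Theorem~\ref{t:types} is proved in Appendix~\ref{a:direct}.

\section{Notation and setup}\label{s:setup}

\subsection{Schubert cells and their conormal spaces}\label{s:conormal}
We write complete flags as $F=(\PP=F^0\supset F^1\supset\dotsb\supset F^{n+1}=0)$. For a $k$-dimensional subspace $V$ there are exactly $k$ indices $p_1<\dotsb<p_k$ with $V\cap F^p\ne V\cap F^{p+1}$. The \textit{position} of $V$ relative to $F$ is the partition with parts $p_j-j+1$. The flags $V_\bullet$ for which $V_k$ has position $\lambda$ form a smooth subvariety $X^\circ_{k,\lambda}(F)$ of codimension $|\lambda|$. Its closure is
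\[
X_{k,\lambda}(F)=\bigcup_{\mu\supseteq\lambda}X^\circ_{k,\mu}(F).
\]
We use the following spaces of endomorphisms of $\PP$,
\[
\nn(F)=\{N\mid NF^p\subseteq F^{p+1}\text{ for all }p\},\qquad
\nn(V)=\{N\mid \im N\subseteq V\subseteq\ker N\}.
\]
Under the trace form they are the annihilators of the Lie algebras of the stabilisers of $F$ and $V$. In the same way the cotangent space of $X$ at $V_\bullet$ is identified with a space of endomorphisms, and $\nn(V_k)$ is the subspace pulled back from $\Gr(k,\PP)$. A Schubert cell of the Grassmannian is an orbit of the stabiliser of $F$. Therefore the conormal space of $X^\circ_{k,\lambda}(F)$ at $V_\bullet$ is
\begin{equation}\label{e:conormal}
\nn(F)\cap\nn(V_k).
\end{equation}
Smooth subvarieties are \textit{transverse} at a point if the sum of their conormal spaces is direct.

\subsection{Wronskians}\label{s:wronskians}
For a subspace $V$ with basis $f_1,\dotsc,f_k$ we set $w_V(t)=\det\big(f_a^{(b-1)}(-t)\big)_{a,b=1}^k$. Expanding in the Pl\"ucker coordinates $p_\lambda$ of $V$ gives
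\begin{equation}\label{e:wronskian}
w_V(t)=\sum_\lambda c_\lambda\,p_\lambda(V)\,(-t)^{|\lambda|},
\end{equation}
with constants $c_\lambda>0$. We need two standard consequences, compare \cite{EH,So2}.
\begin{itemize}
\item[(W1)] The polynomial $w_V$ is nonzero. Its order of vanishing at $t$ is $|\lambda|$, where $\lambda$ is the position of $V$ relative to $F(t)$. In particular $X_{k,\square}(F(t))$ is given by $w_{V_k}(t)=0$.
\item[(W2)] Let $Y\subseteq X$ be the closure of an orbit of the stabiliser of $F(0)$. We call such orbits \textit{cells}. Let $\lambda$ be the position of $V_k$ on the open cell of $Y$. On $Y$ the expression $t^{-|\lambda|}w_{V_k}(t)$ is a polynomial in $t$ with constant term $\pm c_\lambda p_\lambda$, and $p_\lambda$ has no zero on the open cell. If $p_\lambda$ vanishes at a point of a cell of codimension one in $Y$, then $Y$ is smooth at this point and $p_\lambda$ is a reduced local equation for that cell.
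\end{itemize}
The last statement holds because $Y$ is normal and the multiplicities in the Chevalley formula for the divisor of $p_\lambda$ are at most one in type $A$, see \cite{Br}.

\subsection{Total positivity and the superpotential}
In the main text $B_+$ is the group of real invertible upper-triangular matrices. Its totally positive part $B_+(\R_{>0})$ is the open subset on which every minor that does not vanish identically on $B_+$ is positive. Let $\UToep_{n+1}(\R_{>0})$ be the set of unipotent Toeplitz matrices in it. Note that upper-triangular Toeplitz matrices commute with $E$.

For $y\in U_-$ let $\chi(y)=\tr(Ey)$ be the sum of the subdiagonal entries. This is a homomorphism $U_-\to(\R,+)$. If $u$ is an invertible upper-triangular Toeplitz matrix, then
\begin{equation}\label{e:character}
\tr(Eg)=\chi(u\inv gu)\qquad\text{for }g\in uU_-u\inv .
\end{equation}

\begin{defn}
Let $\Delta_k$ be the minor on the first $k$ rows and the last $k$ columns, for $1\le k\le n+1$. For $k\le n$, let $\Delta_k'$ be obtained from it by moving the last of these rows down by one, and $\Delta_k''$ by moving the first of these columns left by one. The \textit{superpotential} is
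\[
W=\sum_{k=1}^n\frac{\Delta_k'+\Delta_k''}{\Delta_k}.
\]
For $a\in B_+(\R_{>0})$ let $Z_a$ be the set of $b\in B_+(\R_{>0})$ with $\Delta_k(b)=\Delta_k(a)$ for all $k$.
\end{defn}

Row and column operations show that, for $y,y'\in U_-$,
\begin{equation}\label{e:equivariance}
\Delta_k(ygy')=\Delta_k(g),\qquad W(ygy')=\chi(y)+W(g)+\chi(y').
\end{equation}
A matrix $g$ with all $\Delta_k(g)\neq0$ has a unique factorisation $g=yg_0y'$ with $g_0$ antidiagonal and $y,y'\in U_-$, and then $W(g)=\chi(y)+\chi(y')$. So $W$ is the function of \cite{BK,R08} that is used in \cite[Section~3]{R25}. We rely on the following theorem of Rietsch, which is recalled in that section.

\begin{theorem}[\cite{R03,R06,R08}]\label{t:Rietsch}
For $a\in\UToep_{n+1}(\R_{>0})$, the restriction of $W$ to $Z_a$ has exactly one critical point, namely $a$. Moreover, $\UToep_{n+1}(\R_{>0})$ is homeomorphic to $\R_{>0}^n$.
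\end{theorem}

\section{An inequality along Toeplitz chains}\label{s:inequality}

In this section we prove Theorem~\ref{t:inequality}. We start with a single Toeplitz matrix.

\begin{lemma}\label{l:minimum}
Let $a\in\UToep_{n+1}(\R_{>0})$. Suppose that $ya=by'$ with $y,y'\in U_-$ and $b\in B_+(\R_{>0})$. Then $\chi(y)\ge\chi(y')$, with equality only if $y=y'=1$.
\end{lemma}

\begin{proof}
Write the elements of $B_+(\R_{>0})$ as a positive diagonal matrix times a product of elementary Jacobi matrices with positive parameters, taken along a reduced expression of the longest permutation \cite{Lu}. In this chart all minors are polynomials with nonnegative coefficients and the $\Delta_k$ are monomials, see for instance \cite[Section~2]{R25}. So in logarithmic coordinates $Z_a$ is an affine subspace, and $W$ is a positive combination of exponentials of linear functions. In particular $W$ is convex. By Theorem~\ref{t:Rietsch} it attains its minimum over $Z_a$ at $a$ and nowhere else.

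By \eqref{e:equivariance} we have $b\in Z_a$ and $\chi(y)-\chi(y')=W(b)-W(a)\ge0$. If equality holds then $b=a$, so $ya=ay'$. Uniqueness of the factorisation through an antidiagonal matrix now gives $y=y'=1$.
\end{proof}

\begin{example}
Let $n=1$ and $a=\exp(tE)$, and let $\chi(y)=c$. Then $b$ is totally positive when $1+ct>0$. We find $\chi(y')=c/(1+ct)$, so that $\chi(y)-\chi(y')=c^2t/(1+ct)$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{t:inequality}]
Put $z_i=u_i\inv g_iu_i\in U_-$ and $a_i=u_i\inv u_{i+1}$. The relation $g_1\dotsm g_s=1$ becomes
\begin{equation}\label{e:word}
z_1a_1z_2a_2\dotsm a_{s-1}z_s=u_1\inv u_s .
\end{equation}
We move the lower-triangular factors to the right. Set $y_1=z_1$, and for $i=1,\dotsc,s-1$ define $b_i\in B_+$ and $y_i',y_{i+1}\in U_-$ by
\[
y_ia_i=b_iy_i',\qquad y_{i+1}=y_i'z_{i+1}.
\]
The set $B_+U_-$ is open, and the two factors of an element depend continuously on it. Hence this recursion is defined when the $g_i$ are close enough to $1$, and then $b_i$ is close to $a_i$ and lies in $B_+(\R_{>0})$.

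The left-hand side of \eqref{e:word} equals $b_1\dotsm b_{s-1}y_s$. The right-hand side is upper-triangular, so $y_s=1$. Using \eqref{e:character} we obtain
\[
\sum_{i=1}^s\tr(Eg_i)=\chi(y_1)+\sum_{i=1}^{s-1}\big(\chi(y_{i+1})-\chi(y_i')\big)=\sum_{i=1}^{s-1}\big(\chi(y_i)-\chi(y_i')\big).
\]
By Lemma~\ref{l:minimum} every term of the last sum is nonnegative. If the sum is zero, then all $y_i$ and $y_i'$ are equal to $1$, and therefore so are all $z_i$.
\end{proof}

\section{Transversality at real points}\label{s:transversality}

\begin{defn}
A sequence of flags $F_1,\dotsc,F_s$ is \textit{admissible} if either $F_i=u_iF(0)$ for a Toeplitz chain, or $F_i=F(\bt^{(i)})$ for separated ordered tuples $\bt^{(i)}$.
\end{defn}

Osculating flags $F(t_1),\dotsc,F(t_s)$ with $t_1<\dotsb<t_s$ are admissible in both ways. The goal of this section is the following proposition.

\begin{prop}\label{p:transverse}
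Let $(k_i,\lambda_i)_{i=1}^s$ be a monotone Schubert problem of any weight, and let $F_1,\dotsc,F_s$ be admissible. Then the $X^\circ_{k_i,\lambda_i}(F_i)$ are transverse at every common real point.
\end{prop}

Secant flags are not Toeplitz translates of $F(0)$ in general. The next lemma reduces them to osculating flags.

\begin{lemma}\label{l:factor}
Let $\bt$ be ordered, and let $N\in\nn(F(\bt))$ be real with $N^2=0$. Then $N=\nu_1+\dotsb+\nu_n$ with real $\nu_p\in\nn(F(t_p))$, in such a way that for all $\ep$ the matrix $1+\ep N$ is the product of the $1+\ep\nu_p$ in an order in which the $t_p$ weakly increase.
\end{lemma}

\begin{proof}
Let $m_p$ be the number of $q<p$ with $t_q=t_p$, and let $\eta_p(f)=f^{(m_p)}(-t_p)$. The functionals $\eta_1,\dotsc,\eta_n$ are linearly independent, and $F^p(\bt)$ is the common kernel of the first $p$ of them. So we may write $N=\sum_p\nu_p$, where $\nu_p(f)=\eta_p(f)\phi_p$ for a real polynomial $\phi_p\in F^p(\bt)$. The subspace $F^{m_p+1}(t_p)$ contains $\phi_p$ and is killed by $\eta_p$. Hence $\nu_p\in\nn(F(t_p))$.

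Let $N_p=\nu_{p+1}+\dotsb+\nu_n$. Since $\eta_q(\phi_r)=0$ for $q\le r$, we have $\nu_pN_p=0$ and $N_p\phi_p=N\phi_p$. The equation $N^2=0$ and the independence of the $\eta_p$ give $N\phi_p=0$. Therefore $N_p\nu_p=0$ as well, and
\[
1+\ep N_{p-1}=(1+\ep\nu_p)(1+\ep N_p)=(1+\ep N_p)(1+\ep\nu_p).
\]
Apply this for $p=1,\dotsc,n$ in turn, using the first form if $t_p$ is the smallest of $t_p,\dotsc,t_n$ and the second form otherwise.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:transverse}]
Let $V_\bullet$ be a common real point. The conormal spaces \eqref{e:conormal} are defined over $\R$. So it suffices to show that real matrices
\[
N_i\in\nn(F_i)\cap\nn(V_{k_i})\qquad\text{with}\qquad N_1+\dotsb+N_s=0
\]
must all vanish. If $k_j\le k_i$ then $\im N_j\subseteq V_{k_j}\subseteq V_{k_i}\subseteq\ker N_i$, so that $N_iN_j=0$. In particular $N_i^2=0$. We claim that
\begin{equation}\label{e:product}
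(1+\ep N_1)(1+\ep N_2)\dotsm(1+\ep N_s)=1\qquad\text{for all }\ep\in\R.
\end{equation}
If the $k_i$ weakly decrease, then all terms of degree at least two in $\ep$ vanish, and the product is $1+\ep\sum N_i=1$. If they weakly increase, the same reasoning gives $(1-\ep N_s)\dotsm(1-\ep N_1)=1$, and \eqref{e:product} follows by taking inverses. Now fix a small $\ep\ne0$.

Suppose $F_i=u_iF(0)$ for a Toeplitz chain. As $\nn(F(0))$ consists of the strictly lower-triangular matrices, $g_i=1+\ep N_i$ lies in $u_iU_-u_i\inv$. Furthermore
\[
\sum_i\tr(Eg_i)=\ep\,\tr\Big(E\sum_iN_i\Big)=0 .
\]
By Theorem~\ref{t:inequality} every $g_i$ equals $1$, so every $N_i$ is zero.

Suppose instead that $F_i=F(\bt^{(i)})$. Expand each factor of \eqref{e:product} by Lemma~\ref{l:factor}. Since the tuples are separated, the points attached to the new factors weakly increase from left to right. Multiplying together the factors attached to the same point, we get a relation $g_1\dotsm g_r=1$ with $g_j\in\exp(\tau_jE)U_-\exp(-\tau_jE)$, where $\tau_1<\dotsb<\tau_r$. The function $\tr(E\,\cdot\,)$ is additive on each of these groups by \eqref{e:character}. So again $\sum_j\tr(Eg_j)=\ep\tr(E\sum_iN_i)=0$, and all $g_j$ equal $1$. Each $1+\ep N_i$ is a product of some of the $g_j$, and thus $N_i=0$.
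\end{proof}

\begin{cor}\label{c:real}
Consider a monotone Schubert problem and admissible flags.
\begin{enumerate}
\item If the weight exceeds $D$, there is no real solution.
\item If the weight equals $D$, every real solution lies in all the $X^\circ_{k_i,\lambda_i}(F_i)$ and is a transverse intersection point. The number of real solutions is finite, and it is constant along continuous paths of admissible sequences.
\end{enumerate}
\end{cor}

\begin{proof}
A real solution lies in $X^\circ_{k_i,\mu_i}(F_i)$ for some $\mu_i\supseteq\lambda_i$, and Proposition~\ref{p:transverse} gives $\sum|\mu_i|\le D$. This proves (1) and the first claim of (2). The real solutions are then isolated in the compact space $X(\R)$, so there are finitely many. When the flags move slightly, each of them continues to exactly one nearby real solution by the implicit function theorem. By compactness no others appear.
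\end{proof}

\begin{example}
Let $n=2$ and $K=\{1,2\}$, so that $D=3$. Impose two divisor conditions on $V_1$ at $t_1,t_2$ and two on $V_2$ at $t_3,t_4$. Then $V_1$ is spanned by $(x+t_1)(x+t_2)$, and $V_2$ by $(x+t_3)^2$ and $(x+t_4)^2$. We have $V_1\subset V_2$ exactly when the two pairs of points are harmonic. This happens for some interlacing pairs, so monotonicity is needed in Corollary~\ref{c:real}.
\end{example}

\section{The monotone conjecture}\label{s:monotone}

We now pass from real solutions to complex ones. It is convenient to treat all partitions of a given size together.

\begin{defn}
For $\bk\in K^m$ and $\bt\in\C^m$, let $\Sigma(\bk,\bt)$ be the set of $V_\bullet\in X$ such that
\[
\prod_{j:\,k_j=k}(t-t_j)\quad\text{divides}\quad w_{V_k}(t)\qquad\text{for every }k\in K.
\]
We call $(\bk,\bt)$ a \textit{monotone list of length $m$} if $\bt$ is real, $\bk$ and $\bt$ weakly increase, and $t_j<t_{j+1}$ whenever $k_j<k_{j+1}$.
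\end{defn}

Locally on $X$, the set $\Sigma(\bk,\bt)$ is cut out by $m$ equations depending polynomially on $\bt$, namely the coefficients of the remainders. By (W1) it is a union of intersections \eqref{e:intersection} of weight $m$ for osculating flags. We will prove the following theorem.

\begin{theorem}\label{t:wronskian}
Let $(\bk,\bt)$ be a monotone list of length $m$. Then $\Sigma(\bk,\bt)$ is empty or of pure codimension $m$. If $m=D$, all of its points are real.
\end{theorem}

\subsection{} We first need some parameter values at which all solutions are real. The following lemma and its proof are due to Sottile \cite{So2}.

\begin{lemma}\label{l:Sottile}
For every $\bk\in K^D$ there is a nonempty open set of real $t_1<\dotsb<t_D$ for which $\Sigma(\bk,\bt)$ is a finite set of real points.
\end{lemma}

\begin{proof}
We choose $t_D>t_{D-1}>\dotsb>0$ in turn. Once $d$ of them are chosen, let $\Sigma_d$ be the zero set of the corresponding equations $w_{V_{k_j}}(t_j)=0$. We arrange that
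\begin{itemize}
\item[(i)] $\Sigma_d$ misses all cells of dimension less than $d$;
\item[(ii)] $\Sigma_d$ meets each cell of dimension $d$ only in real points, and at these points the $d$ equations have independent differentials along the cell.
\end{itemize}
Both hold for $d=0$. Assume them for $d$, and consider the additional equation $w_{V_k}(t)=0$ with $k=k_{D-d}$. The union of the cells of dimension at most $d$ is compact and meets $\Sigma_d$ in a finite set. By (W1) no point of this set satisfies the new equation for small $t>0$. This gives (i) for $d+1$.

Let $Y$ be the closure of a cell of dimension $d+1$. On $Y$ we divide the new equation by $t^{|\lambda|}$, as in (W2). By (W2), (i) and (ii), the solutions on $Y$ of the resulting $d+1$ equations at $t=0$ are real smooth points of $Y$ at which the differentials are independent. Since $Y$ is compact and the equations are real, the implicit function theorem shows that the same holds for all small real $t$. This gives (ii) for $d+1$.

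For $d=D$ we obtain one $\bt$ at which all solutions are real and nondegenerate. This property persists in a real neighbourhood of $\bt$.
\end{proof}

\begin{lemma}\label{l:isolated}
If $(\bk,\bt)$ is a monotone list of length $D$, then every isolated point of $\Sigma(\bk,\bt)$ is real.
\end{lemma}

\begin{proof}
By Corollary~\ref{c:real}, the number $r$ of real points of $\Sigma(\bk,\bt')$ is the same for all $\bt'$ in the chamber $\mathcal C=\{t_1'<\dotsb<t_D'\}\subset\R^D$. There is a dense Zariski open set $\mathcal U\subseteq\C^D$ on which the cardinality of $\Sigma(\bk,\bt')$ is constant. It meets the open set of Lemma~\ref{l:Sottile}, so this cardinality is $r$. Hence $\Sigma(\bk,\bt')$ consists of real points for all $\bt'\in\mathcal U\cap\mathcal C$.

Now $\bt$ is a limit of points of $\mathcal U\cap\mathcal C$. An isolated solution of $D$ holomorphic equations in $D$ variables persists under small perturbations of the equations. So an isolated point of $\Sigma(\bk,\bt)$ is a limit of real points.
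\end{proof}

\subsection{} It remains to exclude complex components of excess dimension. We do this by cutting them down to real points.

\begin{lemma}\label{l:cut}
For each $k\in K$ fix a nonempty open interval $J_k\subseteq\R$ and an invertible matrix $v_k$. Let $Y\subseteq X$ be closed of pure dimension $d$, and let $C$ be an irreducible component of $Y$. Then there are $d$ divisors of the form $X_{k,\square}(v_kF(t))$, with $t\in J_k$ and distinct values of $t$, whose common intersection with $Y$ is finite and contains a point of $C$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. If $d>0$, choose $k$ such that $V_k$ is not constant on $C$. Each $H(t)=X_{k,\square}(v_kF(t))$ is the preimage of a hyperplane section of $\Gr(k,\PP)$, and so it meets $C$. By (W1) a given point lies on $H(t)$ for only finitely many $t$. So for all but finitely many $t\in J_k$ the divisor $H(t)$ contains no component of $Y$. Then $Y\cap H(t)$ has pure dimension $d-1$ and has a component inside $C$. Apply the induction hypothesis, after shrinking the intervals so that they avoid $t$.
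\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:wronskian}]
The second statement follows from the first and Lemma~\ref{l:isolated}. Every component of $\Sigma(\bk,\bt)$ has codimension at most $m$. Suppose some component $C$ has codimension less than $m$, and take $m$ minimal. Let $Y$ be defined by the first $m-1$ pairs $(k_j,t_j)$. By minimality $Y$ has pure codimension $m-1$, and so $C$ is a component of $Y$.

Choose disjoint open intervals $J_k$, arranged in the order of $k$, such that $J_k$ lies to the right of all $t_j$ with $k_j\le k$ and to the left of all other $t_j$. Lemma~\ref{l:cut} with $v_k=1$ provides $D-m+1$ new pairs. Together with the first $m-1$ pairs they form a monotone list of length $D$, whose set $\Sigma$ is finite and contains a point of $C$. This point is real by Lemma~\ref{l:isolated}. But it lies in $\Sigma(\bk,\bt)$ too, so it is a real solution of a monotone problem of weight $D+1$. This contradicts Corollary~\ref{c:real}(1).
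\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:monotone}]
The substitution $x\mapsto-x$ takes $F(t)$ to $F(-t)$, so we may assume that the $k_i$ weakly increase. Repeat each pair $(k_i,t_i)$ exactly $|\lambda_i|$ times. This gives a monotone list of length $D$, and by (W1) its set $\Sigma$ contains the intersection \eqref{e:intersection}. The intersection is therefore finite and real by Theorem~\ref{t:wronskian}, and transverse by Corollary~\ref{c:real}(2).
\end{proof}

\section{Toeplitz flags and secant flags}\label{s:general}

Theorems~\ref{t:Toeplitz} and~\ref{t:secant} both follow from the next result.

\begin{theorem}\label{t:admissible}
For a monotone Schubert problem of weight $D$ and admissible flags, the intersection \eqref{e:intersection} is real and transverse.
\end{theorem}

\begin{proof}
Every admissible sequence is joined to a sequence of osculating flags by a path of admissible sequences. For Toeplitz chains this holds because the real unipotent Toeplitz matrices and $\UToep_{n+1}(\R_{>0})$ are both path connected, see Theorem~\ref{t:Rietsch}. For secant flags we shrink each tuple linearly to its smallest entry. By Corollary~\ref{c:real} and Theorem~\ref{t:monotone}, the number of real solutions therefore equals the intersection number of the Schubert classes. A finite intersection cannot have more points than this. We have thus shown the following.

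\smallskip
\noindent($*$) \textit{If the intersection is finite, then it is real and transverse.}
\smallskip

To finish, we show that for monotone problems of any weight $m$ and admissible flags, no component of \eqref{e:intersection} has codimension less than $m$. Suppose $C$ is such a component, with $m$ minimal. Remove one box from one of the $\lambda_i$, and let $Y$ be the resulting intersection. Its components have codimension at most $m-1$ because $X$ is smooth. By minimality $Y$ has pure codimension $m-1$, and $C$ is one of its components.

For each $k\in K$ choose a place in the sequence where conditions on $V_k$ can be inserted so that the problem stays monotone. At such a place we can insert any finite number of flags $v_kF(t)$, with $t$ in a suitable interval $J_k$, and keep the sequence admissible. In the secant case we take $v_k=1$ and an interval in the appropriate gap between or beyond the tuples. In the Toeplitz case we take $v_k=u_i$ and $J_k\subseteq(0,\delta)$ to insert just after $F_i$; here $\exp(-tE)u_i\inv u_{i+1}$ remains totally positive if $\delta$ is small. To insert before $F_1$ we take $v_k=u_1$ and negative $t$. If several $k$ use the same place, we give them disjoint intervals in the required order.

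Lemma~\ref{l:cut} now produces a monotone problem of weight $D$, with admissible flags, whose intersection is finite and contains a point of $C$. By ($*$) this point is real. Putting the box back, it is a real solution of a monotone problem of weight $D+1$, which contradicts Corollary~\ref{c:real}(1).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:Toeplitz} and~\ref{t:secant}]
Only the rectangles in Theorem~\ref{t:secant} need a comment. If $\lambda$ has $a$ rows of length $b$, then $X_{k,\lambda}(F)$ is given by $\dim(V_k\cap F^p)\ge a$, where $p=k-a+b$. The subspace $F^p(\bt)$ does not change if we sort $t_1,\dotsc,t_p$ increasingly and replace the remaining entries by the largest of these. The new tuple is ordered, and the tuples remain separated. So Theorem~\ref{t:admissible} applies.
\end{proof}

\appendix

\section{A direct computation and the proof of Theorem~\ref{t:types}}\label{a:direct}

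For the chain $\exp(t_iE)$, the second order part of Theorem~\ref{t:inequality} has a direct proof which works in any type. Let $\mathfrak g=\nn_-\oplus\mathfrak h\oplus\nn_+$ be the split real Lie algebra of $G$. Its Killing form $\langle\ ,\ \rangle$ is positive definite on $\mathfrak h$.

\begin{prop}\label{p:direct}
Let $t_1<\dotsb<t_s$, and let $N_i\in\Ad(\exp(t_ie))\nn_-$ satisfy $\sum N_i=0$. Then
\[
\sum_{i<j}\langle e,[N_i,N_j]\rangle\le0,
\]
with equality only if all $N_i$ vanish.
\end{prop}

\begin{proof}
Set $Y(t)=\Ad(\exp(-te))\sum_{t_i<t}N_i$. This function vanishes outside $[t_1,t_s]$, satisfies $\dot Y=-[e,Y]$ away from the $t_j$, and jumps at $t_j$ by $\nu_j=\Ad(\exp(-t_je))N_j\in\nn_-$. Write $Y=R+S$ with $R\in\mathfrak h\oplus\nn_+$ and $S\in\nn_-$, and let $h$ be the $\mathfrak h$-component of $[e,S]\in\mathfrak h\oplus\nn_-$. Then $R$ is continuous, and away from the $t_j$ we have
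\[
\dot R=-[e,R]-h,\qquad \dot S=-[e,S]+h.
\]
Consider $\Phi=\langle[e,R],S\rangle$. By invariance of the form, and because $[e,R]\in\nn_+$ is orthogonal to $h$,
\[
\dot\Phi=-\langle[e,[e,R]],S\rangle-\langle[e,h],S\rangle-\langle[e,R],[e,S]\rangle=\langle h,[e,S]\rangle=\langle h,h\rangle .
\]
Since $[e,S]$ is orthogonal to $\nn_-$, the jump of $\Phi$ at $t_j$ is
\[
\langle[e,R],\nu_j\rangle=\langle[e,Y(t_j)],\nu_j\rangle=\sum_{i<j}\langle e,[N_i,N_j]\rangle,
\]
where the sum is over $i$. The total change of $\Phi$ is zero, and so
\[
\sum_{1\le i<j\le s}\langle e,[N_i,N_j]\rangle=-\int_{t_1}^{t_s}\langle h,h\rangle\,dt\le0 .
\]

If equality holds then $h=0$. So $R$ solves a homogeneous linear equation with initial value zero, and $R=0$. On each interval $(t_j,t_{j+1})$ the function $Y$ now takes values in $\nn_-$, and hence so do its derivatives $\pm\ad(e)^mY$. If $Y\ne0$, the last nonzero one of these is an element of $\nn_-$ commuting with $e$. This is impossible, as the centraliser of the regular nilpotent $e$ lies in $\nn_+$. Thus $Y=0$ and all $N_i$ vanish.
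\end{proof}

\begin{remark}
For the matrices in the proof of Proposition~\ref{p:transverse} we have $\sum_{i<j}[N_i,N_j]=\pm(\sum N_i)^2=0$. So Proposition~\ref{p:direct} gives a second proof of Proposition~\ref{p:transverse} for osculating flags, which is all that Theorem~\ref{t:monotone} requires.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{t:types}]
We may assume $t_1<\dotsb<t_s$. At a common real point, the conormal space of $\exp(t_ie)C_i$ is the intersection of $\Ad(\exp(t_ie))\nn_-$ with the nilradical of the Lie algebra of the stabiliser of the point. This nilradical is abelian. So all brackets in Proposition~\ref{p:direct} vanish, and transversality follows. As before, it implies the analogue of Corollary~\ref{c:real}.

Suppose $G$ is simply laced. Then $G/P$ is the orbit of the highest weight line in a minuscule representation, with highest weight $\omega$ say. This representation has a real weight basis $(v_\mu)$ in which the simple root vectors act by matrices with entries $0$ and $1$. Let $p_\mu$ be the corresponding coordinates. The Schubert cells are the $B_-$-orbits of the points $[v_\mu]$, and the orbit of $[v_\mu]$ has codimension equal to the height $\operatorname{ht}(\omega-\mu)$. For $z\in G/P$ we have
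\[
w_z(t):=p_\omega(\exp(-te)z)=\sum_\mu c_\mu\,p_\mu(z)\,(-t)^{\operatorname{ht}(\omega-\mu)}
\]
with all $c_\mu>0$. This replaces \eqref{e:wronskian}. On the orbit of $[v_\mu]$ the coordinate $p_\mu$ is nowhere zero, and all other nonzero coordinates have lower weight. This gives (W1). The multiplicities in the Chevalley formula are pairings of $\omega$ with coroots and so are at most one, which gives (W2).

Section~\ref{s:monotone} uses nothing about $X$ beyond its being smooth and projective, (W1), (W2) and Corollary~\ref{c:real}. It therefore applies to $G/P$, with the single polynomial $w_z$ in place of the family $(w_{V_k})_{k\in K}$, and shows that the intersection is real and transverse.
\end{proof}

\end{document}
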